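\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{innerintro}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerintro{#1}\innerintro}{\endinnerintro}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem*{Outline}{Outline}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}

\title{Connected limit sets of Kleinian groups need not be path connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Mj, a connected limit set of a finitely generated Kleinian group acting on $\H^3$ is locally connected, and hence path connected. We show that path connectivity fails in $\H^4$. There is a discrete, purely loxodromic, finitely generated free subgroup of $\Isom(\H^4)$ whose limit set is connected, although a generic point of it lies on no arc. The proof rests on a combination theorem for limit sets, modelled on one of Ben-Zvi for CAT(0) boundaries. The same groups show that in $\H^4$ strong convergence does not imply convergence of limit sets.
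\end{abstract}

\maketitle

\section{Introduction}

A \emph{Kleinian group} is a discrete subgroup $\Gamma$ of $\Isom(\H^n)$. Its \emph{limit set} $\Lambda(\Gamma)\subset S^{n-1}$ is the set of accumulation points of an orbit. This paper answers the following question.

\begin{question}\label{q:main}
Let $\Gamma$ be a finitely generated Kleinian group with connected limit set. Must $\Lambda(\Gamma)$ be path connected?
\end{question}

There are two grounds for expecting that it must. The first is the classical theory. A connected limit set is locally connected, and so path connected, if $\Gamma$ is geometrically finite \cite{Bow99}. The same holds for every finitely generated $\Gamma$ when $n=3$, by Mj's theorem \cite{Mj14}, which builds on \cite{AM96}. Mj asked whether local connectivity holds for every continuum with a convergence action of a finitely generated group \cite{Mj09}. Question \ref{q:main} asks for much less.

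The second is that path connectivity can survive when stronger properties fail. Boundaries of one-ended CAT(0) groups with isolated flats are often not locally connected, but Ben-Zvi proved that they are always path connected \cite{Ben19}. He cuts the boundary into a tree of blocks and shows that each point outside the blocks is determined by its itinerary in the tree. Paths in the blocks can then be strung together to reach that point. We bring this method to limit sets, where it lets us decide exactly which points are joined by paths.

\begin{introthm}{\ref{thm:main}}
For every $n\geq4$ there is a discrete, purely loxodromic, finitely generated free group $\Gamma<\Isom(\H^n)$ whose limit set is connected but not path connected. Moreover, the points of $\Lambda(\Gamma)$ that lie on no arc of $\Lambda(\Gamma)$ include a dense $G_\delta$ subset.
\end{introthm}

By Mj's theorem, the bound $n\geq 4$ is optimal. The group belongs to a family that shows several kinds of behavior.

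\begin{introthm}{\ref{thm:family}}
There is a strongly continuous family $\rho_\xi$ of discrete, faithful, purely loxodromic representations of a finitely generated free group in $\Isom(\H^4)$, parametrized by a Cantor set, in which each of the following holds for a dense set of $\xi$:
\begin{enumerate}
\item the limit set is disconnected;
\item the limit set is path connected but not locally connected;
\item the limit set is connected but not path connected.
\end{enumerate}
The limit set does not vary continuously with $\xi$ in the Hausdorff metric.
\end{introthm}

Case (2) shows that a failure of local connectivity does not by itself answer Question \ref{q:main}. The last assertion also contrasts with $\H^3$, where strong convergence implies convergence of limit sets (combine \cite{Bow13} with \cite[Chapter 2]{McM96}).

The closest earlier results concern Cannon--Thurston maps. Baker and Riley found a free subgroup of a hyperbolic group with no such map \cite{BR13}. Recently Dular \cite{Dul26} obtained free and surface Kleinian groups with no such map in some $\H^n$, and Ray \cite{Ray26} obtained free ones. The absence of this map does not obstruct paths, and we know of no earlier connected limit set of a finitely generated Kleinian group that is not path connected. Several of our ingredients have precedents. Kernels of maps to $\Z$ were used to build exotic groups in $\H^4$ by Kapovich--Potyagailo \cite{KP91} and Bowditch--Mess \cite{BM94}. A loxodromic fixed point lying in the limit set of a distorted subgroup also occurs in \cite{BR13}. Blocks and itineraries go back to Croke--Kleiner \cite{CK00} and Mooney \cite{Moo10}, and oscillation obstructs paths in the Croke--Kleiner boundary \cite{CMT06}.

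Our groups are free products $\Gamma=K\ast F$. The limit set of the fixed group $K$ lies in a thin tube, whose $F$-translates are disjoint and accumulate on a compact set $Y$. The blocks are the translates of $\Lambda(K)$ and of $Y$. The combination theorem, Theorem \ref{thm:combo}, says that $\Lambda(\Gamma)$ is connected, or path connected, exactly when $Y$ is. It also decides which points outside the blocks lie on arcs. When $F$ is Fuchsian, $Y$ is a planar set determined by one geodesic ray, and we are free to choose that ray.

\begin{Outline}
Section \ref{sec:examples} describes three choices of $Y$, and Section \ref{sec:background} collects the results we quote. Section \ref{sec:K} constructs $K$. We prove the combination theorem in Section \ref{sec:blocks} and realize the three examples in Section \ref{sec:fixing}. Section \ref{sec:paths} studies paths in the third example and proves the two theorems above.
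\end{Outline}

\section{Key Examples}\label{sec:examples}

Fix a compact hyperbolic torus $S$ with one geodesic boundary component, and let $F_0<\PSL_2(\R)$ be its Fuchsian group. This group is free of rank $2$ and purely loxodromic. Its limit set is a Cantor set in $\partial\H^2$, whose complementary intervals we call \emph{gaps}.

Given $\xi\in\Lambda(F_0)$, project a geodesic ray ending at $\xi$ to $\H^2/F_0$, and let $\omega(\xi)\subset\H^2$ be the preimage of its set of accumulation points. This is a closed union of geodesics with endpoints in $\Lambda(F_0)$, and it depends only on the orbit $F_0\xi$. Let $\Sigma$ be the sphere obtained by doubling the closed disc $\overline{\H^2}$ along its boundary, and let $\pi\colon\Sigma\to\overline{\H^2}$ be the folding map. Put
\[Y(\xi)=\Lambda(F_0)\cup\pi^{-1}(\omega(\xi)).\]
A geodesic $m$, together with its endpoints, doubles to a circle $\widehat m\subset\Sigma$.

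\begin{example}\label{ex:spiral}
Let $\xi$ be an endpoint of a lift of a nonseparating simple closed geodesic. Some essential geodesic arc orthogonal to $\partial S$ misses this curve. A lift of the arc extends to a geodesic $\sigma$ with endpoints in two different gaps. The circle $\widehat\sigma$ misses $Y(\xi)$ and separates it, so $Y(\xi)$ is disconnected.
\end{example}

\begin{example}\label{ex:dense}
Let $\xi$ be the forward endpoint of a geodesic whose forward orbit is dense in the nonwandering set of the geodesic flow. Then $\omega(\xi)$ contains every geodesic with both endpoints in $\Lambda(F_0)$, so $Y(\xi)$ is path connected.
\end{example}

\begin{example}\label{ex:lam}
Let $\mu\subset\H^2$ be the preimage of the stable geodesic lamination of a pseudo-Anosov homeomorphism of $S$. Its complement in $S$ is a single crown around $\partial S$. We use the following standard facts; see \cite{CB88} and \cite[Chapter 8]{Thu}.
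\begin{enumerate}[(L1)]
\item No leaf is closed or isolated, and every half-leaf is dense in $\mu/F_0$.
\item Each component $R$ of $\H^2\sm\mu$ is convex and is bounded by a bi-infinite sequence of leaves, its \emph{sides}. Consecutive sides share an endpoint, called a \emph{tip}. The sequence converges to the two ends of a gap $J_R$, and every gap arises in this way.
\item Two distinct leaves share an endpoint only if they are consecutive sides of such a component.
\end{enumerate}
There are countably many sides and uncountably many leaves. Let $\xi$ be an endpoint of a leaf that is not a side. By (L1), $\omega(\xi)=\mu$. We show in Section \ref{sec:paths} that $Y(\xi)$ is connected but not path connected.
\end{example}

\section{Kleinian Groups and Coxeter Groups}\label{sec:background}

We identify $\partial\H^4$ with $S^3=\R^3\cup\{\infty\}$ and refer to \cite{Rat06} for background. The limit set of a non-elementary Kleinian group is the closure of the orbit of any one of its points. It is unchanged on passing to a subgroup of finite index or to an infinite normal subgroup. It is connected if the group is finitely generated and one-ended.

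If a M\"obius map $k$ does not fix $\infty$, and $c=k^{-1}(\infty)$, then there is $r=r(k)>0$ with
\begin{equation}\label{eq:mob}
|kz-kw|=\frac{r^2|z-w|}{|z-c|\,|w-c|},\qquad |kz-k\infty|=\frac{r^2}{|z-c|}.
\end{equation}
A M\"obius map that takes a closed round ball into its interior is loxodromic.

\begin{thm}[\cite{Vin85}; see also {\cite[Chapter 12]{Rat06}}]\label{thm:vinberg}
Let $G$ be an indecomposable symmetric matrix with exactly $n$ positive eigenvalues and one negative eigenvalue. Suppose that its diagonal entries are $1$, and that each other entry is $-\cos(\pi/m_{st})$ with $m_{st}\geq 2$ an integer, or is at most $-1$ (put $m_{st}=\infty$). Then $G$ is the Gram matrix of a polyhedron $\Pi\subset\H^n$. The reflections in its faces generate a geometrically finite group, which is the Coxeter group with exponents $m_{st}$ and has fundamental domain $\Pi$. Each parabolic fixed point is equivalent to an ideal point of $\Pi$, whose stabilizer is generated by the reflections in the faces through it.
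\end{thm}

\begin{thm}[\cite{Bow99}]\label{thm:bow}
A connected limit set of a geometrically finite Kleinian group is locally connected.
\end{thm}

A Coxeter group is \emph{two-dimensional} if any three of its generators generate an infinite group. Its torsion-free subgroups of finite index then have finite two-dimensional classifying spaces. The subgroup generated by a set $A$ of generators has Euler characteristic
\[\chi(A)=1-\frac{|A|}{2}+\sum_{\{s,t\}\subset A}\frac1{2m_{st}}.\]

\begin{thm}[{\cite[Corollary 1.6 and Theorem 1.7]{FLS26}, \cite[Theorem 1.4]{JL25}}]\label{thm:fls}
Let $W$ be a two-dimensional Coxeter group with $\chi(A)\leq0$ whenever $\langle A\rangle$ is infinite. Then finitely generated subgroups of $W$ are finitely presented, and $W$ is virtually free-by-cyclic. (The free kernel is not asserted to be finitely generated.)
\end{thm}

\begin{thm}\label{thm:alg}\leavevmode
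\begin{enumerate}
\item In a finitely generated Coxeter group, each element of infinite order has a power that is nonzero in $H_1(N;\Q)$ for some subgroup $N$ of finite index. This holds because the group is virtually RFRS \cite{HW10,Ago08}.
\item If $N$ is finitely generated and a nonzero $\varphi\colon N\to\Z$ has finitely generated kernel, then so does every $\psi\colon N\to\Z$ whose direction in $H^1(N;\R)$ is close enough to that of $\varphi$ \cite{BNS87}.
\item A finitely presented normal subgroup of infinite index in a finitely generated group of cohomological dimension $2$ is free \cite{Bie76}.
\end{enumerate}
\end{thm}

\section{A Free Group in a Tube}\label{sec:K}

We construct $K$ as a normal subgroup that meets a rank one cusp group trivially. Its limit set then runs out to the cusp point, although no nontrivial element of $K$ fixes that point.

Let $W$ be the Coxeter group on $a,a',u,b,b',v$ with
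\[m_{aa'}=m_{bb'}=\infty,\qquad m_{au}=m_{a'u}=m_{bv}=m_{b'v}=4,\]
and with $m_{st}=3$ for all $s\in\{a,a',u\}$ and $t\in\{b,b',v\}$.

\begin{lem}\label{lem:W}
The group $W$ satisfies the hypotheses of Theorem \ref{thm:fls}, and $\chi(W)=0$. It acts on $\H^4$ as a geometrically finite reflection group in which $aa'$ is parabolic. Every parabolic element of $W$ is conjugate to a power of $aa'$.
\end{lem}

\begin{proof}
Any three generators either include a pair with exponent $\infty$ or have exponents $3,3,4$. So $W$ is two-dimensional. If $A$ has $i\geq1$ elements from the first triple and $j\geq1$ from the second, then
\[\chi(A)\leq1-\frac{i+j}2+\frac{ij}6+\frac{i+j-2}8,\]
with equality for $i=j=3$. For $(i,j)=(1,2),(1,3),(2,2),(2,3),(3,3)$ the right side is $-\frac1{24},-\frac14,-\frac1{12},-\frac18,0$. Each of the two triples has $\chi=-\frac14$, and the two infinite dihedral subgroups have $\chi=0$. This proves the first assertion.

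Take the Gram matrix with $\langle e_a,e_{a'}\rangle=-1$ and $\langle e_b,e_{b'}\rangle=-\lambda$, where $\lambda=(11+8\sqrt2)/7>1$. The vectors $e_a-e_{a'}$ and $e_b-e_{b'}$ have positive norm and are orthogonal to each other. They are also orthogonal to $e_a+e_{a'}$, $e_u$, $e_b+e_{b'}$, $e_v$, whose Gram matrix is
\[\begin{pmatrix}0&-\sqrt2&-2&-1\\-\sqrt2&1&-1&-\frac12\\-2&-1&2-2\lambda&-\sqrt2\\-1&-\frac12&-\sqrt2&1\end{pmatrix}.\]
The upper left $2\times2$ block has signature $(1,1)$. Its Schur complement is
\[\begin{pmatrix}4+2\sqrt2-2\lambda&1\\1&(3+\sqrt2)/2\end{pmatrix},\]
which is positive semidefinite of rank one by the choice of $\lambda$. So the full matrix has four positive eigenvalues and one negative eigenvalue, and Theorem \ref{thm:vinberg} applies with $n=4$.

The mirrors of $a$ and $a'$ are tangent at infinity, so $aa'$ is parabolic. The stabilizer of a parabolic ideal point of $\Pi$ is an infinite, virtually abelian subgroup generated by some of the generators. Any three generators have $\chi<0$, so it is $\langle a,a'\rangle$ or $\langle b,b'\rangle$. The second is excluded because $\lambda>1$.
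\end{proof}

Given a line $\ell\subset\R^3$, write
\[T_0=\{z\in\R^3:d(z,\ell)\leq1\},\qquad T=\{z\in\R^3:d(z,\ell)<20\}.\]
Neither set contains $\infty$. We call $T$ the \emph{tube}.

\begin{prop}\label{prop:K}
For any line $\ell$ there is a finitely generated, free, purely loxodromic Kleinian group $K<\Isom(\H^4)$ such that:
\begin{enumerate}
\item $k(S^3\sm T_0)\subset T_0$ for every $k\neq1$ in $K$;
\item $\Lambda(K)$ is path connected, and $\infty\in\Lambda(K)\subset T_0\cup\{\infty\}$;
\item every point of $T_0$ is at distance less than $3$ from $\Lambda(K)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose $K$. By Theorems \ref{thm:fls} and \ref{thm:alg}(1), there is a torsion-free, free-by-cyclic, normal subgroup $N$ of finite index in $W$ such that some power $t$ of $aa'$ is nonzero in $H_1(N;\Q)$. Since $\chi(N)=0$ and $N$ is not cyclic, $N$ is not virtually free. So there is a surjection $\varphi\colon N\to\Z$ with free kernel $L$.

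The groups $H_i(L;\Q)$ are finitely generated $\Q[\Z]$-modules, and the alternating sum of their ranks is $\chi(N)=0$. Here $H_0$ has rank zero and $H_2=0$. So $H_1(L;\Q)$ is a torsion module and has finite dimension. Hence $L$ is finitely generated.

The $W$-conjugates of $t$ give finitely many classes in $H_1(N;\Q)$, all nonzero. By Theorem \ref{thm:alg}(2), some $\psi\colon N\to\Z$ is nonzero on each of them and has finitely generated kernel $K$. This kernel is finitely presented by Theorem \ref{thm:fls}, and so free by Theorem \ref{thm:alg}(3). It contains no parabolic element, by Lemma \ref{lem:W}, and it meets $P=\langle a,a'\rangle$ trivially. Also $\Lambda(K)=\Lambda(N)=\Lambda(W)$. The group $N$ is one-ended, so this set is connected. By Theorem \ref{thm:bow} it is locally connected, and hence path connected.

Now we choose coordinates. The null vector $e_a+e_{a'}$ is orthogonal to $e_a$ and $e_{a'}$ and pairs negatively with the other four normals. Put the corresponding ideal point of $\Pi$ at $\infty$. Then $\Pi$ is the region between two parallel vertical hyperplanes and outside four hemispheres. Choose a solid cylinder in $\R^3$, perpendicular to the hyperplanes, that contains the four corresponding balls and whose radius is at least the translation length of $aa'$. After applying a similarity, this cylinder is $T_0$.

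Let $U=\R^3\sm T_0$. Each point of $U$ has a neighborhood whose intersection with $\H^4$ lies in $P\cdot\Pi$. Hence $wU\cap U=\emptyset$ for all $w\in W\sm P$. Such a $w$ does not fix $\infty$, because two solid cylinders cannot cover $\R^3$. The open set $wU$ does not contain $\infty$, because every neighborhood of $\infty$ meets $U$. So $wU\subset T_0$, and $w\infty\in T_0$ by continuity. This proves (1). It also shows that $\Lambda(W)=\overline{W\infty}\subset T_0\cup\{\infty\}$, which completes (2). Finally, $\Lambda(W)$ is invariant under a translation along $\ell$ of length at most $1$, which gives (3).
\end{proof}

For $k\neq1$ in $K$, let $D_k=k(S^3\sm T)$, and let $B_k$ be the closed ball of radius $1$ about $k\infty$. The concentric ball $2B_k$ of radius $2$ lies in $T$.

\begin{lem}\label{lem:D}
The set $D_k$ lies in the interior of $B_k$. The sets $D_k$ are pairwise disjoint, their spherical diameters tend to $0$, and they accumulate only on $\Lambda(K)$.
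\end{lem}

\begin{proof}
By Proposition \ref{prop:K}(1), the $K$-translates of $S^3\sm T_0$ are pairwise disjoint, and $c=k^{-1}\infty\in T_0$. Choose a closed unit ball $Q_k$ that misses $T_0$ and has its center at distance $3$ from $c$. By \eqref{eq:mob}, the round ball $kQ_k$ has diameter at least $r(k)^2/8$ and lies within $r(k)^2/2$ of $k\infty$. It is contained in $T_0$, so $r(k)^2\leq16$. Again by \eqref{eq:mob}, $D_k$ lies within $r(k)^2/19<1$ of $k\infty$.

The balls $kQ_k$ are pairwise disjoint. So along any sequence of distinct elements with $k\infty$ bounded, $r(k)\to0$. If instead $k\infty\to\infty$, then $B_k$ shrinks to $\infty$ in $S^3$. Since $k\infty\in\Lambda(K)$, the lemma follows.
\end{proof}

\section{Block Decompositions}\label{sec:blocks}

Throughout this section, $F<\Isom(\H^4)$ is a nontrivial, purely loxodromic Kleinian group such that
\begin{equation}\label{eq:F}
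\infty\in\Lambda(F)\qquad\text{and}\qquad fT\cap T=\emptyset\ \text{ for all } f\neq1 \text{ in } F.
\end{equation}
Put $\Gamma=\langle K,F\rangle$. Let $Y$ be the set of limits of sequences $f_jz_j$, where $z_j\in T_0$ and the $f_j\in F$ are distinct. The set $Y$ is closed and $F$-invariant, contains $\Lambda(F)$, and misses every $fT$. The union $Y\cup\bigcup_ffT_0$ is closed.

\begin{lem}\label{lem:pingpong}
The group $\Gamma$ is discrete, purely loxodromic, and equal to $K\ast F$. Its limit set $\Lambda$ satisfies
\begin{align}
\Lambda&=Y\sqcup\bigsqcup_{f\in F}f(\Lambda\cap T),\qquad \Lambda\cap T\subset T_0,\label{eq:1}\\
\Lambda\cap T&=\bigl(\Lambda(K)\sm\{\infty\}\bigr)\cup\bigcup_{k\neq1}k(\Lambda\sm T).\label{eq:2}
\end{align}
\end{lem}

\begin{proof}
Let $O=S^3\sm\bigcup_ffT_0$. By Proposition \ref{prop:K}(1) and \eqref{eq:F}, a reduced word $f_0k_1f_1\cdots k_mf_m$ with $m\geq1$ maps $O$ into $f_0T_0$. Here $f_0$ and $f_m$ may be trivial. Thus every nontrivial element of $K\ast F$ moves the open set $T\sm T_0\subset O$ off itself. So $\Gamma=K\ast F$, and $\Gamma$ is discrete. An element not conjugate into a factor is conjugate to a word $k_1f_1\cdots k_mf_m$ with all syllables nontrivial. This word maps $B_{k_1}\subset T$ into $D_{k_1}$, so it is loxodromic.

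Since $\infty\in O$, we have $\Lambda=\overline{\Gamma\infty}\subset Y\cup\bigcup_f fT_0$. Conversely, let $f_jz_j\to y\in Y$. The ball of radius $3$ about $z_j$ lies in $T$ and meets $\Lambda(K)$. The images of these balls under the $f_j$ are disjoint round balls, so they shrink to $y$. Hence $y$ is a limit of points of $f_j(\Lambda(K)\cap T)$. In particular $Y\subset\Lambda$, which proves \eqref{eq:1}.

A point of $\Gamma\infty\cap T$ is the image of $\infty$ under a reduced word beginning with some $k\in K$, so it lies in $D_k$. The set $\Lambda(K)\cup\bigcup_kD_k$ is closed by Lemma \ref{lem:D}, and \eqref{eq:2} follows.
\end{proof}

By \eqref{eq:1}, for each $\gamma\in\Gamma$ the set $\gamma(\Lambda\cap T)$ is open in $\Lambda$, and its frontier in $\Lambda$ is the single point $\gamma\infty$. We refer to this as the \emph{cut property}.

The terms in the next definition follow \cite{Ben19}.

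\begin{defn}
The \emph{blocks} of $\Lambda$ are the sets $\gamma\Lambda(K)$ and $\gamma Y$ for $\gamma\in\Gamma$. A point of $\Lambda$ is \emph{rational} if it lies in a block, and \emph{irrational} otherwise.
\end{defn}

Let $z$ be irrational. Applying \eqref{eq:1} and \eqref{eq:2} alternately gives a sequence $f_1,k_1,f_2,k_2,\dots$, with all terms after the first nontrivial, such that
\[z\in\gamma_m(\Lambda\sm T)\quad\text{for all }m\geq 1,\qquad\text{where }\gamma_m=f_1k_1\cdots f_mk_m.\]
This sequence is the \emph{itinerary} of $z$. The next lemma shows that no other point has the same itinerary. In Ben-Zvi's language, every irrational point is \emph{lonely}.

\begin{lem}\label{lem:lonely}
The sets $\gamma_m(S^3\sm T)$ are nested, and their diameters tend to $0$. The irrational points form a dense $G_\delta$ subset of $\Lambda$.
\end{lem}

\begin{proof}
Put $\gamma_0=1$ and $B^m=\gamma_{m-1}f_mB_{k_m}$. For $m\geq1$,
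\[B^m\supset\gamma_m(S^3\sm T)\supset\gamma_mf_{m+1}T\supset\gamma_mf_{m+1}(2B_{k_{m+1}})\supset B^{m+1}.\]
So the round balls $B^m$ are nested, and the hyperplanes of $\H^4$ spanned by consecutive ones are at least $\log2$ apart. Their diameters therefore tend to $0$.

We saw above that each point of $Y$ is a limit of points of $\Lambda$ in translates of $T$. Each point of $\Lambda(K)$ is a limit of points of $K\cdot y$, for any $y\in Y\sm\{\infty\}$, and this orbit misses $\Lambda(K)$. So the countably many blocks are closed and nowhere dense in $\Lambda$, and Baire's theorem applies.
\end{proof}

\begin{thm}\label{thm:combo}
Let $F$ satisfy \eqref{eq:F}.
\begin{enumerate}
\item $\Lambda$ is connected if and only if $Y$ is connected.
\item $\Lambda$ is path connected if and only if $Y$ is path connected.
\item An irrational point with itinerary $f_1,k_1,f_2,k_2,\dots$ lies on an arc of $\Lambda$ if and only if, for all large $m$, the points $\infty$ and $f_m\infty$ lie in the same path component of $Y$.
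\item $\Lambda$ is not locally connected at any point of $Y\sm\Lambda(F)$.
\end{enumerate}
\end{thm}

\begin{proof}
The blocks $\Lambda(K)$ and $Y$ share the point $\infty$, and their stabilizers generate $\Gamma$. So the set of rational points is connected if $Y$ is connected, and path connected if $Y$ is path connected. This set is dense, which proves one direction of (1).

For the other direction, let $Y=Y_1\sqcup Y_2$ with each $Y_i$ closed and nonempty. Choose neighborhoods $U_i$ of $Y_i$ with disjoint closures. For all but finitely many $f$, the connected set $f(T_0\cup\{\infty\})$ lies in $U_1\cup U_2$, and hence in the $U_i$ that contains $f\infty$. So the two sets $Y_i\cup\bigcup_{f\infty\in Y_i}f(\Lambda\cap T)$ are closed. They partition $\Lambda$.

Recall that in a Hausdorff space, distinct points joined by a path are joined by an arc. We claim:
\begin{equation}\label{eq:arc}
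\text{an arc of $\Lambda$ with both endpoints in $\gamma Y$ is contained in $\gamma Y$.}
\end{equation}
Otherwise, by \eqref{eq:1}, the arc meets some $\gamma f(\Lambda\cap T)$. By the cut property it then passes through $\gamma f\infty$ twice, which is impossible. In particular, if $\Lambda$ is path connected, then so is $Y$.

Now let $z$ be irrational, and suppose an arc joins $z$ to $y\neq z$. By Lemma \ref{lem:lonely}, $y\notin\gamma_m(\Lambda\sm T)$ for large $m$. On the other hand,
\[z\in\gamma_mf_{m+1}(\Lambda\cap T)\subset\gamma_m(\Lambda\sm T).\]
By the cut property, the arc passes through both $\gamma_m\infty$ and $\gamma_mf_{m+1}\infty$. By \eqref{eq:arc}, the points $\infty$ and $f_{m+1}\infty$ are joined by an arc in $Y$.

Conversely, suppose these points are joined in $Y$ for all $m\geq M\geq 1$. Join $\gamma_m\infty$ to $\gamma_mf_{m+1}\infty$ in the block $\gamma_mY$, and continue to $\gamma_{m+1}\infty$ in the block $\gamma_mf_{m+1}\Lambda(K)$. Both blocks lie in $\gamma_m(\Lambda\sm T)$, and these sets shrink to $z$. So the concatenation over all $m\geq M$ extends to a path from $\gamma_M\infty$ to $z$. This proves (3). It also completes (2), since it joins every irrational point to a rational one when $Y$ is path connected.

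For (4), let $V$ be a neighborhood in $\Lambda$ of a point of $Y$, and suppose $V$ misses $\Lambda(F)$. Then $V$ meets some $f(\Lambda\cap T)$ and its complement, but it does not contain $f\infty$. By the cut property, $V$ is disconnected.
\end{proof}

\section{Fixing the Second Factor}\label{sec:fixing}

Use coordinates $x=(x_1,x_2,x_3)$ on $\R^3$, and let $C$ be the $x_1$-axis together with $\infty$. The group $\PSL_2(\R)$ acts on $S^3$ by M\"obius maps, preserving each half-plane bounded by $C$. So it preserves the angle $\theta$ around $C$, and it commutes with the map
\[\pi\colon S^3\to\overline{\H^2},\qquad\pi(x)=x_1+i\eta(x),\qquad\eta(x)=\sqrt{x_2^2+x_3^2}.\]
We measure $\theta$ so that $x_3=\eta\sin\theta$. We identify $\Sigma$ with $\{x_3=0\}\cup\{\infty\}$. On this sphere, $\pi$ is the folding map of Section \ref{sec:examples}.

Take $\ell=\{x_1=0,\ x_3=h\}$. Here $h>20$ is so large that
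\begin{equation}\label{eq:h}
\log\frac{h+20}{h-20}+\frac{40}{h-20}
\end{equation}
is less than the translation length of every nontrivial element of $F_0$. Fix $K$ as in Proposition \ref{prop:K}. For $\xi\in\Lambda(F_0)$, let $g_\xi\in\PSL_2(\R)$ be the rotation about $i$ that takes $\xi$ to $\infty$, and put $F_\xi=g_\xi F_0g_\xi^{-1}$.

\begin{prop}\label{prop:Y}
The group $F=F_\xi$ satisfies \eqref{eq:F}, and the corresponding set $Y$ is $g_\xi Y(\xi)$.
\end{prop}

\begin{proof}
Clearly $\infty\in\Lambda(F)$. Suppose that $x$ and $x'=fx$ both lie in $T$. They have the same angle, so $\eta(x)/\eta(x')=x_3/x_3'$. Also $|x_1-x_1'|<40$, and both values of $\eta$ exceed $h-20$. So the hyperbolic distance from $\pi(x)$ to $\pi(x')=f\pi(x)$ is at most \eqref{eq:h}. Hence $f=1$.

Let $f_jz_j\to y$, with $z_j\in T_0$ and the $f_j$ distinct. The set $\pi(T)$ lies in the half-strip $\{|x_1|<20,\ \eta>h-20\}$. This is within bounded distance of the vertical ray to $\infty$, and so of the convex hull of $\Lambda(F)$. Hence if $y\in C$, then $y\in\Lambda(F)$.

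If $y\notin C$, then $f_j\pi(z_j)$ converges in $\H^2$. So $\pi(z_j)$ leaves every compact set, and $\eta(z_j)\to\infty$. It follows that $\sin\theta(z_j)\to0$ and that the distance from $\pi(z_j)$ to $i\eta(z_j)$ tends to $0$. Thus $y\in\Sigma$ and $\pi(y)\in g_\xi\omega(\xi)$.

Conversely, let $w\in g_\xi\omega(\xi)$. Then $w=\lim f_j(i\eta_j)$ for some $\eta_j\to\infty$ and distinct $f_j\in F$. The points $z_j^\pm=\bigl(0,\pm(\eta_j^2-h^2)^{1/2},h\bigr)$ lie on $\ell$, and $f_jz_j^\pm$ converge to the two points of $\Sigma$ over $w$. Since $\Lambda(F)\subset Y$, we are done.
\end{proof}

Define $\rho_\xi\colon K\ast F_0\to\Isom(\H^4)$ to be the identity on $K$ and conjugation by $g_\xi$ on $F_0$. By Lemma \ref{lem:pingpong}, it is discrete, faithful and purely loxodromic. Write $\Lambda_\xi$ for its limit set. The translates of $T$ under $F_\xi$ miss $\Sigma$, so \eqref{eq:1} gives
\begin{equation}\label{eq:slice}
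\Lambda_\xi\cap\Sigma=g_\xi Y(\xi).
\end{equation}

Representations $\rho_j$ converge \emph{strongly} to $\rho$ if they converge on each element, and every limit of a subsequence of elements $\rho_j(\gamma_j)$ lies in the image of $\rho$.

\begin{lem}\label{lem:strong}
If $\xi_j\to\xi$, then $\rho_j=\rho_{\xi_j}$ converges strongly to $\rho_\xi$.
\end{lem}

\begin{proof}
Convergence on each element is clear. It is enough to show that $\rho_j(\gamma_j)$ cannot converge along a subsequence on which the $\gamma_j$ are distinct. Fix a round ball $Q\subset T\sm T_0$. We show that, after passing to a further subsequence, the round balls $\rho_j(\gamma_j)Q$ shrink to points. By a diagonal argument, we may assume that one of the following cases holds.

First, for each $m$ the first $m$ syllables of $\gamma_j$ may be eventually constant. Then for large $j$ the ball $\rho_j(\gamma_j)Q$ lies in arbitrarily many nested balls as in Lemma \ref{lem:lonely}. The outermost of these converges as $j\to\infty$, and consecutive hyperplanes are at least $\log2$ apart. So the diameters tend to $0$.

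Otherwise $\gamma_j=\beta s_j\delta_j$ in reduced form, where $\beta$ is fixed and the $s_j$ are distinct elements of one factor. Since $\rho_j(\beta)$ converges, we may ignore $\beta$. If $s_j\in K$, then $\rho_j(s_j\delta_j)Q$ is either $s_jQ$ or a subset of $D_{s_j}$. The balls $s_jQ$ are disjoint, so in both cases the diameters tend to $0$.

If $s_j\in F_0$, then $\rho_j(s_j\delta_j)Q\subset\rho_j(s_j)T$. The elements $\rho_j(s_j)$ leave every compact subset of $\PSL_2(\R)$. As in the proof of Proposition \ref{prop:Y}, the sets $\rho_j(s_j)T$ then accumulate only on $\Sigma$. So round balls inside them shrink to points.
\end{proof}

\section{Paths along a Lamination}\label{sec:paths}

We return to Example \ref{ex:lam}, and write $Y_\mu=\Lambda(F_0)\cup\pi^{-1}(\mu)\subset\Sigma$.

\begin{lem}\label{lem:conn}
The set $Y_\mu$ is connected.
\end{lem}

\begin{proof}
Let $c\colon Y_\mu\to\{0,1\}$ be continuous. By (L2), the circles over the sides of a region $R$ form a connected chain whose closure contains both ends of $J_R$. So $c$ takes the same value at the two ends of each gap. Its restriction to $\Lambda(F_0)$ therefore extends continuously to $\partial\H^2$, and is constant. Every circle over a leaf meets $\Lambda(F_0)$, so $c$ is constant.
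\end{proof}

The regions of $\H^2\sm\mu$ form one $F_0$-orbit, and the stabilizer of a region has finitely many orbits of sides. So, by (L2) and (L3), there is $\varepsilon>0$ such that nonconsecutive sides of a region are more than $\varepsilon$ apart.

A \emph{transversal} is a geodesic segment $\tau$ of length less than $\varepsilon$ that is transverse to $\mu$ and has its endpoints on leaves. The geodesic containing $\tau$ cuts $\partial\H^2$ into a left and a right open arc. The leaves meeting $\tau$ have one endpoint in each arc, and these endpoints form two disjoint compact sets $E_L$ and $E_R$. Each component of $\tau\sm\mu$ runs between consecutive sides of a region. It therefore determines a tip, which lies in $E_L$ or in $E_R$.

\begin{lem}\label{lem:tips}
If a transversal $\tau$ meets infinitely many leaves, then it has tips on both the left and the right.
\end{lem}

\begin{proof}
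Suppose that no tip is on the right. The map $\tau\cap\mu\to\Lambda(F_0)$ that sends a point to the left endpoint of its leaf is continuous. It takes the same value at the two ends of each component of $\tau\sm\mu$, so it extends continuously to $\tau$. Since $\Lambda(F_0)$ is totally disconnected, the map is constant. Then infinitely many leaves share an endpoint, contrary to (L3). The other side is symmetric.
\end{proof}

\begin{prop}\label{prop:leaf}
If a leaf $m$ is not a side, then the circle $\widehat m$ is a path component of $Y_\mu$.
\end{prop}

\begin{proof}
Suppose that a path $\alpha\colon[0,1]\to Y_\mu$ joins a point of $\widehat m$ to a point $y\notin\widehat m$. Leaves accumulate on $m$ from both sides, and none shares an endpoint with $m$. So there is a transversal $\tau$ from $m$ to a leaf $m'$ such that $\widehat{m'}$ separates $\widehat m$ from $y$. It meets infinitely many leaves, and no leaf is isolated. Hence it contains a monotone sequence of disjoint transversals, each meeting infinitely many leaves. By Lemma \ref{lem:tips}, there is a monotone sequence $I_1,I_2,\dots$ of components of $\tau\sm\mu$ whose tips $z_1,z_2,\dots$ lie alternately in $E_L$ and $E_R$.

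Let $R_j$ be the region containing $I_j$, and let $\sigma_j$ be a geodesic from $z_j$ to a point of the gap $J_{R_j}$. By convexity, $\sigma_j\subset R_j$. It separates the two sides of $R_j$ that meet at $z_j$, so it crosses $\tau$ in $I_j$. Thus the circle $\widehat{\sigma_j}$ separates $\widehat m$ from $y$ in $\Sigma$, and it meets $Y_\mu$ only at $z_j$. Let $t_j$ be the first time at which $\alpha$ meets this circle. Then $\alpha(t_j)=z_j$.

Take consecutive indices $j$ and $j'$, named so that $I_{j'}$ is farther from $m$ than $I_j$. The point $z_{j'}$ is an endpoint of a leaf that crosses $\tau$ beyond $\sigma_j$, and $z_{j'}\neq z_j$. So $\widehat{\sigma_j}$ separates $\widehat m$ from $z_{j'}$, and $t_j<t_{j'}$. The sequence $(t_j)$ is therefore monotone, and it converges. But $\alpha(t_j)$ alternates between the disjoint compact sets $E_L$ and $E_R$. This contradicts the continuity of $\alpha$.
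\end{proof}

\begin{thm}\label{thm:family}
The representations $\rho_\xi$, for $\xi\in\Lambda(F_0)$, are discrete, faithful and purely loxodromic, and they depend strongly continuously on $\xi$. Each of the following holds for a dense set of $\xi$:
\begin{enumerate}
\item $\Lambda_\xi$ is disconnected;
\item $\Lambda_\xi$ is path connected but not locally connected;
\item $\Lambda_\xi$ is connected but not path connected.
\end{enumerate}
The map $\xi\mapsto\Lambda_\xi$ is not continuous in the Hausdorff metric.
\end{thm}

\begin{proof}
The first assertion was proved in Section \ref{sec:fixing}. By Theorem \ref{thm:combo} and Proposition \ref{prop:Y}, Examples \ref{ex:spiral} and \ref{ex:dense} give (1) and (2). Example \ref{ex:lam} gives (3), by Lemma \ref{lem:conn} and Proposition \ref{prop:leaf}. Each property depends only on the orbit $F_0\xi$, which is dense in $\Lambda(F_0)$.

Now take $\xi$ as in Example \ref{ex:lam}, and take $\xi_j\to\xi$ as in Example \ref{ex:dense}. The set $Y(\xi_j)$ does not depend on $j$, and it contains a point $y\notin Y(\xi)$. Then $g_{\xi_j}y\in\Lambda_{\xi_j}$, but the limit $g_\xi y$ is not in $\Lambda_\xi$, by \eqref{eq:slice}.
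\end{proof}

\begin{thm}\label{thm:main}
For every $n\geq4$ there is a discrete, purely loxodromic, finitely generated free group $\Gamma<\Isom(\H^n)$ whose limit set is connected but not path connected. Moreover, the points of $\Lambda(\Gamma)$ that lie on no arc of $\Lambda(\Gamma)$ include a dense $G_\delta$ subset.
\end{thm}

\begin{proof}
Extending the action from $\H^4$ to $\H^n$ does not change the limit set, so we may assume $n=4$. Let $\xi$ be an endpoint of a leaf $m$ of $\mu$ that is not a side, and let $\Gamma=K\ast F_\xi$. This group is finitely generated and free. By Theorem \ref{thm:family} and its proof, it is discrete and purely loxodromic, and its limit set is connected.

By Proposition \ref{prop:leaf}, the path component of $\xi$ in $Y_\mu$ is $\widehat m$. Suppose that $f\xi\in\widehat m$ for some $f\in F_0$. Then the leaves $fm$ and $m$ share an endpoint, so $fm=m$ by (L3). No leaf is closed, so $f=1$.

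Thus, in $Y=g_\xi Y_\mu$, the points $\infty$ and $f\infty$ lie in different path components for every $f\neq1$ in $F_\xi$. By Theorem \ref{thm:combo}(3), no irrational point of $\Lambda(\Gamma)$ lies on an arc. These points form a dense $G_\delta$ subset by Lemma \ref{lem:lonely}.
\end{proof}

The argument uses the free splitting of $\Gamma$ in an essential way. It leaves open whether a finitely generated one-ended Kleinian group can have a limit set that is not path connected.

\end{document}
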